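\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bh}{{\mathbf h}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Siegel Disks of Strongly Dissipative H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Douady's conjecture that Siegel disks of rational maps have Brjuno
rotation numbers was recently proved, and the same statement has been
proposed for dissipative H\'enon maps. We prove it up to an arbitrarily
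small power when the Jacobian is small. For every polynomial $p$ of
degree at least two and every $\eps>0$, if $|b|$ is small enough, then
the rotation number of every periodic Siegel disk of
$(x,y)\mapsto(p(x)-by,x)$ satisfies
$\sum q_n^{-1-\eps}\log q_{n+1}<\infty$. The bound on $|b|$ depends
neither on the period nor on the rotation number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Results}

Let $\alpha$ be irrational with convergents $p_n/q_n$, and let
$\lambda=e^{2\pi i\alpha}$. One calls $\alpha$ a \emph{Brjuno number} if
$\sum q_n^{-1}\log q_{n+1}<\infty$. For such $\alpha$ all germs
$\lambda z+O(z^2)$ are linearizable \cite{Ru,Br}, and for all other
$\alpha$ the polynomial $\lambda z+z^2$ is not \cite{Yo}. Douady
\cite{Do} conjectured that every rational map of degree at least two
behaves like the quadratic polynomial. P\'erez-Marco \cite{PM} proved
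this outside a pluripolar set of polynomials, and Geyer \cite{Ge1}
proved it for Julia-saturated polynomials. The conjecture is now
settled. Dudko, Luo and Zhang \cite{DLZ} proved it for polynomials,
using a reduction by Buff, Ch\'eritat and Roesch \cite{BCR}, and Geyer
\cite{Ge2} proved it for rational maps.

This paper is about the corresponding question for H\'enon maps
\[
 H(x,y)=(p(x)-by,\;x),\qquad d=\deg p\ge2,\quad 0<|b|<1 .
\]
A \emph{Siegel disk} of period $k$ and irrational rotation number
$\alpha$ is a holomorphic map $h$ from a disk about $0$ to $\C^2$ with
$h'(0)\ne0$ and
\[
 H^k(h(w))=h(\lambda w).
\]
Suppose that a periodic point has $\lambda$ as a multiplier. If the
return map is linearizable there, the point is the center of a Siegel
disk. If $\alpha$ is a Brjuno number, such a disk always exists
\cite{Po}. The converse is suggested, with some caution, in
\cite[\S1.1]{DLZ}.

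\begin{conjecture}\label{conj}
Siegel disks of dissipative H\'enon maps have Brjuno rotation numbers.
\end{conjecture}

The local dynamics at these periodic points is studied in
\cite{FLRT,LRT}, and the golden mean case with small Jacobian in
\cite{GRY}. The classical obstructions to linearization are far from
the conjecture. Cremer's method of counting periodic points needs
$\log q_{n+1}$ to be exponentially large in $q_n$, and the
potential-theoretic method of \cite{PM} leaves out an exceptional set of
maps. The proofs in \cite{Ge1,DLZ,Ge2} all use that there are only
finitely many critical orbits. For a H\'enon map, the position of a
critical point depends on its past \cite{BC}, and no such finiteness is
available.

We call $H$ \emph{normalized} if $|p(x)|\ge10|x|$ for $|x|\ge1$. This
can be achieved by conjugating with a dilation which depends only on
$p$. For a normalized map let
$L=\max_{|x|\le2}\max(1,|p'(x)|,|p''(x)|)$. Here is our main result.

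\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $H$
be a normalized H\'enon map with
\[
 |b|\le\frac1{10L}\qquad\text{and}\qquad
 \eps:=\frac{C_0\log d}{\log(1/|b|)}\le1 .
\]
Then the rotation number of every Siegel disk of $H$, of any period,
satisfies
\[
 \log q_{n+1}\le q_n^{1+\eps}\qquad\text{for all sufficiently large }n.
\]
\end{theorem}

Since $q_n$ grows at least geometrically, this gives
$\sum q_n^{-1-2\eps}\log q_{n+1}<\infty$, and hence the statement in the
abstract. There are no exceptional parameters, and no assumption is made
on the dynamics of $p$. The exponent cannot be lowered below $1$,
because $\log q_{n+1}=O(q_n^{1-\eps})$ implies the Brjuno condition. So
the theorem gives the correct exponent in the limit $b\to0$. For the
unicritical family the condition on $b$ is uniform.

\begin{corollary}\label{cor}
For $d\ge2$ and $\eps>0$ there is $b_0>0$ such that the following holds
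for all $c\in\C$ and $0<|b|<b_0$. If a periodic point of
$(x,y)\mapsto(x^d+c-by,x)$ has a multiplier $e^{2\pi i\alpha}$ with
$\log q_{n+1}>q_n^{1+\eps}$ infinitely often, then it is not the center
of a Siegel disk. In particular it is not linearizable.
\end{corollary}

We do not prove Conjecture~\ref{conj}. The theorem says nothing about
non-Brjuno numbers with $\log q_{n+1}\le q_n^{1+\eps}$, or about
Jacobians which are not small.

The strategy comes from \cite{Ge2}. If $q=q_n$ and $q_{n+1}$ is very
large, then the $q$-th iterate of a rational map with a Siegel disk is
extremely close to the identity on that disk. Geyer shows that the
$O(q)$ critical values of this iterate are too few to keep the region
where this happens from spreading. We replace the plane by a Riemann
surface of almost periodic orbits, and the critical values by those of a
few algebraic curves of degree $q^{O(\eps)}$. This degree is the source
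of the loss in the exponent. The ratio $\log d/\log(1/|b|)$ is familiar
as the order of growth of stable manifolds, see \cite{DL}.

Section~\ref{s:back} collects tools and fixes the parameters.
Section~\ref{s:sheets} introduces the algebraic curves, and
Section~\ref{s:surface} constructs the Riemann surface. In
Section~\ref{s:inj} we show that its universal covering is injective on
a large disk, and in Section~\ref{s:koebe} we prove a substitute for
Koebe's distortion theorem. Section~\ref{s:proof} counts the
obstructions to continuing the surface and completes the proof.

\section{Background and Notation}\label{s:back}

We write $D(x,r)$ for Euclidean disks, $B(w,r)$ for closed disks in the
hyperbolic metric $2|dw|/(1-|w|^2)$ of $\D$, and $\cS f$ for the
Schwarzian derivative. The letters $C,c$ in estimates denote positive
absolute constants. We use the following classical facts, see
\cite{Ah,Du}.

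\begin{itemize}
\item (Landau) If $f$ is holomorphic on $D(0,r)$, omits $2$ and $3$, and
$|f(0)|\le3$, then $r|f'(0)|\le C$.
\item (Bieberbach, Kraus, Koebe) If $f$ is univalent on $D(0,r)$, then
$|f''(0)/f'(0)|\le4/r$, $|\cS f(0)|\le6/r^2$, and $|f'|\ge c|f'(0)|$ on
$D(0,r/2)$.
\item (Nehari) A locally univalent function on a disk is univalent if
$|\cS f|\le1/(2\beta^2)$, where $\beta$ is the distance to the boundary.
\item (Beurling) If $u\le0$ is subharmonic on $\D$, and $u\le-1$ on a
continuum through $0$ of diameter at least $1/100$, then $u\le-c$ on
$D(0,1/2)$.
\end{itemize}

From now on $H$ is normalized and $|b|\le1/(10L)$. Orbits have the form
$(x_j,x_{j-1})$ with $x_{j+1}=p(x_j)-bx_{j-1}$.

\begin{lemma}\label{filt}
Suppose that $|x_{j+1}-p(x_j)+bx_{j-1}|\le1$ for all interior indices of
a sequence which is either bi-infinite and bounded, or finite with both
end terms of modulus at most $4$. Then $|x_j|<1$ for all interior
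indices.
\end{lemma}

\begin{proof}
Otherwise the supremum $R$ of the interior $|x_j|$ satisfies $R\ge1$ and
$10R\le2\max(R,4)+1$, which is impossible.
\end{proof}

The \emph{growth} of a sequence $z_0,\dots,z_l$ in $\C^2$ is the largest
norm of a product $DH(z_{j'-1})\cdots DH(z_j)$ with $0\le j\le j'\le l$.

\begin{lemma}\label{dist}
Let $z_0,\dots,z_l$ lie in the bidisk of radius $3/2$. In (a) and (b)
assume that their growth is at most $G$, where $G\ge\max(l,100L)$, and
let $\delta\le G^{-10}$.
\begin{enumerate}
\item[(a)] Moving each $z_j$ by at most $\delta$ changes each of the
above products by at most $G^4\delta$.
\item[(b)] If $|z_{j+1}-H(z_j)|\le\delta$ for all $j$ and
$|z-z_0|\le\delta$, then $|H^j(z)-z_j|\le G^3\delta$ for $j\le l$.
\item[(c)] If the $z_j$ form an orbit, and there are non-zero vectors
with $v_{j+1}=DH(z_j)v_j$ and $|v_i|\le R|v_j|$ for all $i,j$, then the
growth is at most $10LR^2$.
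\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the change is at most $G((1+LG\delta)^l-1)$. In (b), assuming the
claim for all earlier indices, variation of constants gives
$|H^j(z)-z_j|\le(l+1)G(\delta+LG^6\delta^2)\le G^3\delta$. For (c), use
orthonormal frames with first vector $v_j/|v_j|$. The matrices become
triangular, with diagonal entries of moduli $|v_{j+1}|/|v_j|$ and
$|b||v_j|/|v_{j+1}|$. The diagonal entries of a product are at most $R$,
and its third entry is at most $3LR^2\sum_{i\ge0}|b|^i$.
\end{proof}

\subsection*{Parameters}
Fix a Siegel disk $h$ of period $k$. After rescaling, and replacing $h$
by $H^{-1}\circ h$ if necessary, we may assume that $h$ is holomorphic
near $\overline\D$ and that its first coordinate has no critical point
there. The signs $\lesssim$, $\gtrsim$ denote inequalities up to factors
which may depend on $H$ and $h$, but not on $n$.

Let $\kappa\ge1$ be the absolute constant found in
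Section~\ref{s:koebe}; its value does not depend on any of the choices
made here. Let $a$ be a large absolute constant. For $q=q_n$ put
\[
 m=kq,\qquad K=q^{100(\kappa+2)},\qquad\eta=K^{-a}.
\]
Let $N$ be the least positive integer with $|b|^{N/2}\le\eta$, and put
\[
 A=10\,d^{N+3},\qquad T=qA^3\log^3q .
\]
Then $N\lesssim\log q$ and
\begin{equation}\label{Abound}
 A\le10\,d^4K^{2a\log d/\log(1/|b|)} .
\end{equation}
We take $C_0$ so large in terms of $a$ and $\kappa$ that, for large $q$,
\eqref{Abound} gives $A\le q^{\eps/100}\le q^{1/100}$. Then
$T\log^2q\le q^{1+\eps}\le q^2$. So Theorem~\ref{main} will follow if we
derive a contradiction from the assumption that
\begin{equation}\label{ass}
 \log q_{n+1}\ge T\log^2q
\end{equation}
for arbitrarily large $n$. We assume \eqref{ass} until the end of the
proof, and $q$ is always taken sufficiently large.

A quantity is \emph{moderate} if it is at most $K^C$, and \emph{tiny} if
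it is at most $\eta^cK^C$, where $C,c$ are absolute and \emph{do not
depend on $a$}. Only finitely many such exponents occur. We fix $a$ so
large that each tiny quantity in the proof is much smaller than the
reciprocal of each moderate one. A quantity is \emph{negligible} if it
decays faster than every power of $q$.

\section{Sheets}\label{s:sheets}

For $y^\circ\in\{2,3\}$ let $P_l(s)$ be the first coordinate of
$H^l(s,y^\circ)$. It is a polynomial of degree $d^l$; we suppress
$y^\circ$ in the notation. Let $\cC$ be the union of the four curves
\[
 H^l(\{y=y^\circ\})=\{(P_l(s),P_{l-1}(s)):s\in\C\},\qquad
 l\in\{N,N+1\},\quad y^\circ\in\{2,3\}.
\]
Let $V$ consist of $0$ and the critical values of all $P_l$ with
$N\le l\le N+3$. Put
\[
 \rho(x)=\dist(x,V).
\]
Then $\#V\le A$ and $\rho(x)\le|x|$.

If $|x^\circ|\le2$ and $x^\circ\notin V$, then the part of $\cC$ over
$D(x^\circ,\rho(x^\circ))$ consists of at most $A$ graphs of functions
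$g=P_{l-1}\circ P_l^{-1}$. We call them \emph{sheets}. By
Lemma~\ref{filt}, if $|P_l(s)|\le4$ then $|P_i(s)|<1$ for $0\le i<l$.
Hence $|g|<1$. Moreover, one recovers $l$, $y^\circ$ and $s$ from a
point of a sheet by following its backward orbit until $|y|\ge1$.
Therefore different sheets are disjoint.

\begin{lemma}\label{landau}
If $H^{-N-1}(z)$ lies in the closed bidisk of radius $3$, then
$\dist(z,\cC)\le C\eta$. In particular this bound holds for every point
with $|x|\le4$ on a curve $H^l(\{y=y^\circ\})$ with $l\ge N$.
\end{lemma}

\begin{proof}
The Jacobian of $H^{-N-1}$ is $b^{-N-1}$, so its derivative has norm at
least $1/\eta$. Thus for some unit vector $u$, one coordinate $f(t)$ of
$H^{-N-1}(z+tu)$ has $|f'(0)|\ge1/(2\eta)$. By Landau's theorem
$f(t)\in\{2,3\}$ for some $|t|\le C\eta$. Since the first coordinate of
$H^{-N-1}$ is the second coordinate of $H^{-N}$, we get $z+tu\in\cC$ in
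either case. The last claim is trivial for $l=N$, and follows from
Lemma~\ref{filt} for $l>N$.
\end{proof}

\begin{lemma}\label{sheet}
Let $|x^\circ|\le2$ with $1/\rho(x^\circ)$ moderate. Let $E\subset\C^2$
be a connected set lying over $D(x^\circ,\rho(x^\circ)/2)$, within tiny
distance of $\cC$. Then there is a single sheet $g$ such that $y-g(x)$
is tiny on $E$.
\end{lemma}

\begin{proof}
The sheets have moderate slopes over $D(x^\circ,2\rho(x^\circ)/3)$. So
for some tiny $\eta_1$, the relatively closed sets
$E_g=\{(x,y)\in E:|y-g(x)|\le\eta_1\}$ cover $E$. Suppose that
$g\ne\tilde g$ and $E_g$ meets $E_{\tilde g}$. The function
$\log(2/|g-\tilde g|)$ is positive and harmonic, so Harnack's inequality
gives $|g-\tilde g|\le2\eta_1^{1/9}$ on $D(x^\circ,\rho(x^\circ)/2)$. As
$E$ is connected, any two non-empty sets $E_g$ are linked by a chain of
at most $A$ such steps.
\end{proof}

\section{Almost Periodic Orbits}\label{s:surface}

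Consider the space $(\C^2)^{\Z/m}$ with the norm $\|z\|=\max|z_j|$ and
the shift $(\sigma z)_j=z_{j+k}$. Define
\[
 \Delta(z)_j=z_j-H(z_{j-1}),\qquad (M(z)v)_j=DH(z_{j-1})v_{j-1},
\]
so that $D\Delta=I-M$. The operator $M^m$ is block diagonal. Its blocks
$R_j$ are conjugate $2\times2$ matrices with determinant $b^m$. Put
\[
 G(z)=\max_{0\le i\le m}\|M(z)^i\|,\qquad
 \delta(z)=\max\bigl(\|\Delta(z)\|,\ |\det(R_0-I)|\bigr).
\]
Both functions are $\sigma$-invariant, and their logarithms are
plurisubharmonic. For absolute constants $a_1<a_2$, independent of $a$,
let
\[
 U_0=\{G<K,\ \delta<K^{-a_1}\},\qquad U_1=\{G<K-1,\ \delta<K^{-a_2}\}.
\]
By Lemma~\ref{filt}, the entries $z_j=(x_j,y_j)$ of a point of $U_0$
satisfy $|x_j|<1$ and $|y_j|<3/2$. By Lemma~\ref{dist}(a), $G$ and
$\delta$ have moderate Lipschitz constants on balls of radius $K^{-11}$
centered in $U_0$.

\begin{proposition}\label{surface}
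For suitable $a_1,a_2$ there is a $\sigma$-invariant one-dimensional
complex submanifold $S_0\subset U_0$ containing all zeros of $\Delta$ in
$U_0$, and there is a holomorphic map $\pi:U_1\to S_0$ which is the
identity on $S_0\cap U_1$ and satisfies
$\|\pi(z)-z\|\le K^C\delta(z)$.
\end{proposition}

\begin{proof}
Let $z^\circ\in U_0$. On the ball of radius $K^{-11}$ about $z^\circ$ we
have $G\le2K$, and $R_0$ has one eigenvalue near $1$ and one near $0$.
Multiplying the $j$-th entry by $e^{2\pi ij/m}$ conjugates $M$ to
$e^{2\pi i/m}M$. So the spectrum of $M$ consists of all $m$-th roots of
these two eigenvalues, and it is simple. Exactly one point of the
spectrum lies inside the circle $|u-1|=1/m$. On this circle $u^m$ stays
away from $0$ and $1$, so
\[
 (u-M)^{-1}=\sum_{i=0}^{m-1}u^{m-1-i}M^i\,(u^m-M^m)^{-1}
\]
is moderate. Hence
\[
 \Pi=\frac1{2\pi i}\oint(u-M)^{-1}du,\qquad
 Q=\frac1{2\pi i}\oint(u-M)^{-1}\frac{du}{u-1}
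\]
are holomorphic and moderate on the ball. The operator $\Pi$ is a
projection of rank one, $Q\Pi=\Pi Q=0$, and
$Q(I-M)=(I-M)Q=I-\Pi$. Define
\[
 S_0=\{z\in U_0:(I-\Pi(z))\Delta(z)=0\}.
\]
This set is $\sigma$-invariant. With $\Pi^\circ=\Pi(z^\circ)$ and
$Q^\circ=Q(z^\circ)$, consider
\[
 f(z)=\Pi^\circ(z-z^\circ)+Q^\circ(I-\Pi(z))\Delta(z).
\]
Both $f(z^\circ)$ and $Df(z^\circ)-I$ have norm at most
$K^C\delta(z^\circ)$, and $D^2f$ is moderate on half of the ball. These
exponents do not depend on $a_1$. So if $a_1$ is large, $f$ is
biholomorphic on a ball of radius $K^{-C}$ about $z^\circ$ and has a
unique zero $\pi(z^\circ)$ there. This zero satisfies the stated
estimate, and it depends holomorphically on $z^\circ$.

We may assume $\|\Pi-\Pi^\circ\|<1$ on this ball, so that $Q^\circ$ is
injective on $\ker\Pi(z)$. Then $(I-\Pi)\Delta=0$ is equivalent to
$(I-\Pi^\circ)f=0$, which defines a smooth curve through $\pi(z^\circ)$.
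If $z^\circ\in S_0$ then $\pi(z^\circ)=z^\circ$. Finally, if $a_2$ is
large, the Lipschitz bounds give $\pi(U_1)\subset U_0$.
\end{proof}

Let $\bh(w)=(H^j(h(w)))_{0\le j<m}$. We have
$|\lambda^q-1|\le2\pi/q_{n+1}$, and $R_0$ maps $h'(w)$ to
$\lambda^qh'(\lambda^qw)$. Using Lemmas~\ref{filt} and \ref{dist}(c), we
find on $\D$ that
\[
 G\circ\bh\lesssim1,\qquad\delta\circ\bh\lesssim1/q_{n+1},\qquad
 \|\sigma\bh(w)-\bh(\lambda w)\|\lesssim1/q_{n+1}.
\]
Let $S$ be the component of $S_0$ containing the periodic orbit
$\bh(0)$. It is bounded, hence hyperbolic. Let $d_S$ be its hyperbolic
distance, and let $\gamma:\D\to S$ be a universal covering with
$\gamma(0)=\bh(0)$. We write
\[
 z_j(w)=(x_j(w),y_j(w))=\gamma(w)_j,\qquad v_j=z_j'.
\]

The shift lifts to a rotation $w\mapsto\zeta w$ with $\zeta^q=1$. The
map $\pi\circ\bh$ is negligibly close to $\bh$, so by differentiating at
$0$ we see that $\zeta-\lambda$ is negligible. Thus
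$\zeta=e^{2\pi ip_n/q_n}$ has order exactly $q$, and
\begin{equation}\label{sym}
 z_{j+k}(w)=z_j(\zeta w).
\end{equation}
Write $\pi\circ\bh=\gamma\circ\phi$ with $\phi(0)=0$. Since $\gamma$ is
bounded, $|\phi'(0)|\gtrsim1$, so $\phi$ is invertible on a disk of
definite size. Hence there is $r_0\in(0,1/2)$, independent of $n$, such
that for $|w|\le r_0$ the map $\gamma$ is injective and
\begin{equation}\label{base}
 G\circ\gamma\lesssim1,\qquad\delta\circ\gamma\le K^C/q_{n+1},\qquad
 |v_j|\gtrsim1,\qquad|x_0'|\gtrsim1 .
\end{equation}

Let $\Omega=D(0,1-1/(100T))$.

\begin{lemma}\label{inner}
For $w\in\Omega$ the following hold.
\begin{enumerate}
\item[(a)] $\delta(\gamma(w))$ and $v_{j+1}-DH(z_j)v_j$ are negligible,
and $z_j(w)$ is within tiny distance of $\cC$.
\item[(b)] $U_1$ contains the ball of radius $K^{-C_1}$ about
$\gamma(w)$. A point $z\in S_0$ in the ball of half this radius lies in
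$S$, and $d_S(z,\gamma(w))\le4K^{C_1}\|z-\gamma(w)\|$.
\item[(c)] $1/|v_j(w)|$ is moderate.
\item[(d)] If $w'\in\Omega$ and $|z_j(w)-z_j(w')|\le K^{-C_2}$ for one
index $j$, then
\[
 d_S(\gamma(w),\gamma(w'))\le K^{C_2}|z_j(w)-z_j(w')|+\text{negligible}.
\]
\end{enumerate}
Here $C_1,C_2\ge1$ are absolute and independent of $a$.
\end{lemma}

\begin{proof}
Apply the three circles theorem to $\log\delta\circ\gamma$ and
$\log G\circ\gamma$ on $r_0<|w|<1$. By \eqref{base} and \eqref{ass}, for
$|w|\le1-1/(200T)$ we get $-\log\delta\gtrsim\log^2q$ and
$\log(K/G)\gtrsim1/T$. So $\delta$ is negligible and $G\le K-3$.
Cauchy's estimate gives the claim about $v_j$. By Lemma~\ref{dist}(b),
$z_j$ is negligibly close to $H^{N+1}(z_{j-N-1})$, and
Lemma~\ref{landau} completes (a).

The first part of (b) follows from the Lipschitz bounds. The second part
is the Schwarz lemma, applied to $\pi$ on the complex line through
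$\gamma(w)$ and $z$. On the tangent line to $S$, the same argument gives
$\|\gamma'(w)\|\ge K^{-C_1}$. By (a), $\|\gamma'\|\le K|v_j|+$
negligible, and (c) follows. For (d), compare both sequences with the
orbit of $z_j(w')$ using Lemma~\ref{dist}(b), and apply (b).
\end{proof}

\section{Injectivity of the Covering}\label{s:inj}

\begin{lemma}\label{valence}
If $1/\rho(x^\circ)$ is moderate, then for each $j$ at most $A$ points
of $\gamma(\Omega)$ have $x_j=x^\circ$.
\end{lemma}

\begin{proof}
Let $w\in\Omega$ with $x_j(w)=x^\circ$. By Lemma~\ref{sheet} there is a
sheet $g$ such that $y_j-g(x_j)$ is tiny on a disk of radius $K^{-C}$
about $w$. Then $y_j'-g'(x_j)x_j'$ is tiny at $w$, so $1/|x_j'(w)|$ is
moderate by Lemma~\ref{inner}(c). Thus $x_j$ is injective on a disk of
radius $K^{-C}$ about $w$. A second point of $\gamma(\Omega)$ with the
same $x^\circ$ and the same sheet is at tiny hyperbolic distance from
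$\gamma(w)$, by Lemma~\ref{inner}(d). So it equals $\gamma(w)$.
\end{proof}

Put $\tau=K^{-C_2-1}$ and
\[
 s_j(w)=\max_{u\in B(w,1)}|x_j(u)-x_j(w)| .
\]
We call the index $j$ \emph{$\theta$-active at $w$} if
$s_j(w)\ge\theta\max(\rho(x_j(w)),\tau)$. A subset of $\D$ is
\emph{separated} if its points have mutual hyperbolic distances at least
$1$.

\begin{lemma}\label{count}
Suppose that $\gamma$ is injective on $D(0,r)$, where
$r_0\le r\le1-1/T$. Let $\cW\subset\overline{D(0,r)}$ be separated, and
fix $j$.
\begin{enumerate}
\item[(a)] On the hyperbolic $2$-neighborhood of $\overline{D(0,r)}$,
the map $\gamma$ has multiplicity $\lesssim1$.
\item[(b)] If $x^\circ\in\C$, $s\ge\tau^2$ and $R\ge1$, then the number
of $w\in\cW$ with $s_j(w)\ge s$ and $|x_j(w)-x^\circ|\le Rs$ is
$\lesssim AR^2$.
\item[(c)] If $1/q\le\theta\le1$, then $j$ is $\theta$-active at
$\lesssim A^2\theta^{-2}\log q$ points of $\cW$.
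\end{enumerate}
\end{lemma}

\begin{proof}
(a) The translates of $D(0,r)$ under the deck group are disjoint. Each
translate within distance $2$ of a given point $w$ covers a definite
part of the area of $B(w,4)$.

(b) Let $V'=\{\rho<\tau^3\}$ and $s_j(w)\ge s$. We claim that
$x_j|B(w,2)$ covers area at least $cs^2$ in $D(x_j(w),s)\setminus V'$,
counted with multiplicity. By the maximum principle, each hyperbolic
circle about $w$ of radius between $1$ and $2$ contains a point where
$|x_j-x_j(w)|\ge s$. If $|x_j-x_j(w)|\ge s/2$ on all of one such circle,
then $x_j$ covers $D(x_j(w),s/2)$, and the claim holds. Otherwise the
image of each circle has length at least $s/2-2A\tau^3\ge s/4$ in
$D(x_j(w),s)\setminus V'$, and the claim follows from the
Cauchy--Schwarz inequality.

The disks $B(w,2)$ with $w\in\cW$ have bounded overlap. By (a) and
Lemma~\ref{valence}, on their union $x_j$ takes each value outside $V'$
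only $\lesssim A$ times. Comparing with the area of
$D(x^\circ,(R+1)s)$ gives (b).

(c) Sort the points by the element of $V$ nearest to $x_j(w)$ and by the
dyadic size of $\max(\rho(x_j(w)),\tau)$. There are $\lesssim A\log q$
classes, and (b) applies to each of them with $R=2/\theta$.
\end{proof}

\begin{proposition}\label{inj}
The covering $\gamma$ is injective on $D(0,1-1/T)$.
\end{proposition}

\begin{proof}
Otherwise the largest radius of injectivity satisfies
$r_0\le r<1-1/T$. Since $\gamma$ is a local homeomorphism, there are
$w\ne w'$ of modulus $r$ with $\gamma(w)=\gamma(w')$. We will show that
the resulting loop in $S$ is contractible.

For $1/2\le|u|\le r$, the points $\zeta^iu$ can be divided into
$\lesssim1+q(1-|u|)$ separated sets. By \eqref{sym} and
Lemma~\ref{count}(c), the proportion of indices $j\in\Z/m$ which are
$\theta$-active at $u$ is
\begin{equation}\label{prop}
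 \lesssim\bigl(q^{-1}+1-|u|\bigr)A^2\theta^{-2}\log q .
\end{equation}

\emph{The loop is close to the unit circle.} The average
\[
 \varphi(u)=\frac1q\sum_{i=0}^{q-1}\zeta^{-i}x_{ki}(u)
 =\frac1q\sum_{i=0}^{q-1}\zeta^{-i}x_0(\zeta^iu)
\]
depends only on $\gamma(u)$. By the Schwarz lemma,
$|\varphi(u)-x_0'(0)u|\le2|u|^{q+1}$, which is negligible for
$1-|u|\ge q^{-1/2}$. The rest of the radius leading to $w$ or $w'$ is
covered by $\lesssim\log q$ disks $B(u,1)$ centered on it. By
\eqref{prop} with $\theta=q^{-1/8}$, the oscillation of $\varphi$ on
each of them is $\lesssim q^{-1/8}$. As $\varphi(w)=\varphi(w')$ and
$|x_0'(0)|\gtrsim1$, we obtain $|w-w'|\le q^{-1/9}$.

If $1-r\ge q^{-1/10}$, the hyperbolic distance from $w$ to $w'$ tends to
zero with $1/q$. The powers of the deck transformation taking $w$ to
$w'$ then contradict Lemma~\ref{count}(a). So $1-r<q^{-1/10}$. The
geodesic $\Gamma$ from $w$ to $w'$ therefore lies in
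$1-Cq^{-1/10}\le|u|\le r$, and its length is $\lesssim\log q$.

\emph{At some index the loop follows one sheet.} Choose $\lesssim\log q$
points along $\Gamma$, starting at $w$ and ending at $w'$, with
consecutive distances at most $1$. Let $\theta=\log^{-2}q$. By
\eqref{prop}, only a proportion $o(1)$ of the indices are
$\theta$-active at one of these points.

Next consider the indices for which $\rho(x_j(w))$ and
$\rho(x_{j-1}(w))$ are both at most $2\tau$. For these, $z_j(w)$ is
within $5\tau$ of a point of $V\times V$. If $j$ and $j+ki$ give the
same point, then $d_S(\gamma(w),\gamma(\zeta^iw))\le1$ by
Lemma~\ref{inner}(d). By Lemma~\ref{count}(a), this leaves
$\lesssim q^{9/10}$ values of $i$ modulo $q$. So these indices have
proportion $\lesssim A^2q^{-1/10}=o(1)$.

It follows that at least a third of all indices satisfy
$\rho(x_j(w))>2\tau$. Fix one which is not $\theta$-active at any of the
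chosen points, and put $x^\circ=x_j(w)$. Going along $\Gamma$ step by
step, we see that $x_j(\Gamma)\subset D(x^\circ,\rho(x^\circ)/4)$.
Lemma~\ref{sheet} gives a sheet $g$ such that $y_j-g(x_j)$ is tiny on
$\Gamma$.

\emph{Filling the loop.} Define a holomorphic map $Z$ on
$D(x^\circ,\rho(x^\circ))$ by
\[
 Z(x)_{j+i}=H^i(x,g(x)),\qquad0\le i<m .
\]
By Lemma~\ref{dist}(b), $Z(x_j(u))-\gamma(u)$ is tiny for $u\in\Gamma$.
So the closed curves $\gamma|\Gamma$ and $Z\circ x_j|\Gamma$ are
homotopic in $U_1$, by Lemma~\ref{inner}(b). The components of
$Z^{-1}(U_1)$ are simply connected, by the maximum principle for
$G\circ Z$ and $\delta\circ Z$. Hence $\gamma|\Gamma$ is contractible in
$U_1$. Applying $\pi$ shows that it is contractible in $S$, which
contradicts $w\ne w'$.
\end{proof}

\section{A Distortion Theorem}\label{s:koebe}

Lemma~\ref{inner}(c) bounds $1/|v_j|$ by a large power of $K$. We need a
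small power, so that the condition $G<K$ does not obstruct the
continuation of $S$. For an injective map from a disk to $\C$, such a
bound would follow from Koebe's theorem. Here we use the strongly
contracting direction, together with the maximum argument of
Wiman--Valiron theory \cite{Ha}.

\begin{proposition}\label{koebe}
There is an absolute constant $\kappa$ such that
$|v_j(w)|\gtrsim T^{-\kappa}$ for all $j$ and all $|w|\le1-2/T$. In
particular $|v_j(w)|\ge K^{-1/40}$ there.
\end{proposition}

\begin{proof}
On $\Omega$, the eigenvalues of $R_j$ are negligibly close to $1$ and
$0$, and $R_jv_j-v_j$ is negligible. Let $e_j(w)$ be the eigenvector for
the small eigenvalue with $\det(v_j,e_j)=1$. It is holomorphic. The
spectral projection onto the other eigenline is negligibly close to
$R_j$, and its norm is $(1+o(1))|v_j||e_j|$. Therefore
\begin{equation}\label{e}
 1\le|v_j||e_j|\le2\,G\circ\gamma,\qquad
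 DH(z_j)e_j=b(1+\text{negligible})\,e_{j+1},
\end{equation}
where the factor in the second formula is found by taking determinants.
The function $E=\max_j|e_j|$ is moderate on $\Omega$. Also
$E(0)\gtrsim1$, and $E\lesssim1$ for $|w|\le r_0$ by \eqref{base}.

Let $r=1-1/T$. \emph{We claim that for each $r_1>0$ there is $\kappa$,
depending only on $r_1$, such that for large $q$ the maximum of
$(r-|w|)^\kappa E(w)$ over $|w|\le r$ is attained in $|w|\le r_1$.}
Taking $r_1=r_0$, this gives $E\lesssim1$ for $|w|\le1/2$. Taking
$r_1=1/2$, it then gives $E(w)\lesssim(r-|w|)^{-\kappa}$ with an
absolute $\kappa$, and the proposition follows from \eqref{e}.

Suppose that the maximum is attained at $w_0$ with $|w_0|>r_1$, and let
$E_0=E(w_0)=|e_j(w_0)|$. Put
\[
 \ell=\frac{r-|w_0|}{\kappa},\qquad w(s)=w_0+s\ell\frac{w_0}{|w_0|}.
\]
Comparison with $w=0$ shows that $1/\ell$ is moderate. In the rest of
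the proof, $o(1)$ denotes a term which is as small as we like if
$\kappa$ is large in terms of $r_1$, and $q$ is then large. By
maximality,
\[
 E(w(s))\le(1+o(1))\,|e^s|\,E_0\qquad\text{for }|s|\le40 .
\]
So $f(s)=e^{-s}e_j(w(s))/E_0$ satisfies $|f(0)|=1$ and $|f|\le1+o(1)$.
Parseval's identity gives $f(s)=f(0)+o(1)$ for $|s|\le30$.

For $0\le i\le N$ let $Z_i=H^i(z_j)$ and $u_i=DH^i(z_j)e_j/E_0$, both
evaluated at $w(s)$. Then $Z_i-z_{j+i}$ is negligible, and
$|u_i|\le C|b|^i$ by \eqref{e}. Define
\[
 \Psi(s,t)=H^{-N}(Z_N+tu_N).
\]
Put $\beta_i=C|t||b|^i$ and assume $\beta_0\le1/4$. The errors
$\epsilon_i=|H^i\Psi-Z_i-tu_i|$ satisfy $\epsilon_i\le\beta_i^2$. Indeed
$\epsilon_N=0$, and Taylor's formula for $H^{-1}(x,y)=(y,(p(y)-x)/b)$
gives inductively
\[
 \epsilon_{i-1}\le\frac{3L}{|b|}\epsilon_i
 +\frac L{|b|}(\beta_i+\epsilon_i)^2
 \le\frac{7L}{|b|}\beta_i^2\le\beta_{i-1}^2 .
\]
Consequently, with absolute implied constants,
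\[
 \Psi(s,t)=z_j(w(s))+te^sf(s)+O(|t|^2),\qquad
 z_j(w(s))=z_j(w_0)+O(1/\kappa).
\]
The Jacobian of $\Psi$ with respect to $(w,t)$ is
\[
 \frac1{E_0}+t\,b^{-N}\det(\partial_wu_N,u_N)
 =\frac1{E_0}+O(|b|^N/\ell)=\frac{1+\text{tiny}}{E_0}.
\]

Use unitary coordinates centered at $z_j(w_0)$ in which $f(0)=(0,1)$,
and write $\Psi=(\Psi_1,\Psi_2)$. By Rouch\'e's theorem, for $|s|<30$
the equation $\Psi_2(s,t)=0$ has a holomorphic solution
$t(s)=O(1/\kappa)$. Along it $\partial_t\Psi_2=e^s(1+o(1))$. Hence
\[
 \frac d{ds}\Psi_1(s,t(s))=\frac{\det D\Psi}{\partial_t\Psi_2}
 =\text{const}\cdot e^{-s}(1+o(1))
\]
with a non-zero constant. By integration and Rouch\'e's theorem, there
is $s_1$ near $2\pi i$ with $\Psi(s_1,t(s_1))=\Psi(0,t(0))$.

Let $w_1=w(s_1)$. Applying $H^N$, we find that
$z_{j+N}(w_1)-z_{j+N}(w_0)$ is tiny. By Lemma~\ref{inner}(d),
$\gamma(w_1)=\gamma(w_2)$ for some $w_2$ at tiny distance from $w_0$.
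Since $1/\ell$ is moderate, $w_1$ and $w_2$ are distinct points of
$D(0,r)$. This contradicts Proposition~\ref{inj}.
\end{proof}

\section{Counting Obstructions}\label{s:proof}

The circle $|w|=1-100/T$ has hyperbolic length comparable to $T$. We
will see that most of its unit segments carry an obstruction to
continuing $S$, while there is room for only $\lesssim qA^3\log^2q$
obstructions.

Choose $\gtrsim T$ points on this circle with mutual hyperbolic
distances at least $2$. For each such $w$ let $J=J(w)$ be the set of
indices with $|x_j'(w)|\ge2K^{-1/30}$. Since $y_j'-x_{j-1}'$ is
negligible, Proposition~\ref{koebe} shows that $J$ contains one of any
two consecutive indices. For $j\in J$, the function $x_j$ is injective
on $D(w,1/K)$ with $|x_j'|\ge K^{-1/30}$. So the part of this disk where
$\rho(x_j)<K^{-2}$ for some $j\in J$ has area at most
$\pi mAK^{-4+1/15}$. Keeping $J$ and moving $w$ by less than $1/K$, we
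can therefore assume that
\begin{equation}\label{J}
 |x_j'(w)|\ge K^{-1/30},\qquad\rho(x_j(w))\ge K^{-2}\qquad(j\in J).
\end{equation}
After shifting all indices by one if necessary, $0\in J(w)$ for at least
half of the points. Among these, discard the points at which $0$ is
$10^{-3}$-active. By Lemma~\ref{count}(c), we are left with a separated
set $\cW$ with $\#\cW\gtrsim T$.

Fix $w\in\cW$ and regard $J$ as a subset of $\{0,\dots,m\}$ containing
$0$ and $m$. Put $s=s_0(w)$. Since $T\le K^{1/100}$, we have
\[
 K^{-1/20}\le s<10^{-3}\rho(x_0(w)).
\]
By Lemma~\ref{sheet} there is a sheet $g$ such that $y_0-g(x_0)$ is tiny
on $B(w,1)$. Let $f_j(x)$ be the first coordinate of $H^j(x,g(x))$. By
Lemma~\ref{dist}(b),
\begin{equation}\label{shadow}
 f_j\circ x_0-x_j\quad\text{is tiny on }B(w,1)\qquad(-1\le j\le m).
\end{equation}
As $x_m=x_0$, the function $f_m$ is invertible near $x_0(w)$. Near
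$\xi_0=f_m(x_0(w))$ define
\[
 X_j=f_j\circ f_m^{-1},\qquad Z_j=(X_j,X_{j-1}).
\]
Thus $Z_0(\xi),\dots,Z_m(\xi)$ is a true orbit which starts on $\cC$ and
has $X_m(\xi)=\xi$. This remains so under analytic continuation within
$D(\xi_0,100s)$. There, by Lemmas~\ref{filt} and \ref{landau}, all $Z_j$
lie in the bidisk of radius $3/2$ and within tiny distance of $\cC$. Put
\[
 \omega=\Bigl(\sum_{j\in J}\frac{|X_j'|^2}{\rho(X_j)^2}\Bigr)^{1/2},
 \qquad\nu=\max_{j\in J}\Bigl|\frac{X_j''}{X_j'}\Bigr| .
\]
The term $j=m$ shows that $\omega\ge1/2$. By \eqref{J}, \eqref{shadow}
and Cauchy's estimates, at $\xi_0$ we have for $j\in J$
\begin{equation}\label{init}
 K^{-1/20}\le|X_j'|\le K^{1/20},\qquad\rho(X_j)\ge\tfrac12K^{-2},
 \qquad\nu\le K,\qquad\omega\le K^3 .
\end{equation}

Call a radius $r\le100s$ \emph{admissible} if all $X_j$ extend
holomorphically to $D(\xi_0,r)$, with $X_j'\ne0$ and $X_j\notin V$ for
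$j\in J$, and if on this disk
\begin{equation}\label{adm}
 \omega\le\min\Bigl(\frac1{100\beta},K^{10}\Bigr),\qquad
 \nu\le\min\Bigl(\frac5\beta,K^{10}\Bigr),\qquad
 \text{where }\beta=r-|\xi-\xi_0| .
\end{equation}
Small radii are admissible, and so is the supremum of all admissible
radii. From now on $r$ is this supremum, and $D_w=D(\xi_0,r)$.

\begin{lemma}\label{cont}
On $D_w$ the orbit $Z_0,\dots,Z_m$ has moderate growth. The $X_j$ extend
to a neighborhood of $\overline{D_w}$, with $X_j'\ne0$ and $X_j\notin V$
for $j\in J$. For $j\in J$, the function $X_j$ is univalent on $D_w$,
and
\[
 \rho(X_j)\ge K^{-13},\qquad|\cS X_j|\le13\,\omega^2,\qquad
 \nu\le4/\beta .
\]
\end{lemma}

\begin{proof}
Integrating \eqref{adm} along radii and using \eqref{init} gives
$|X_j'|^{\pm1}\le K^{51}$ and $\rho(X_j)\ge K^{-13}$ for $j\in J$. Since
$Z_0$ lies on a sheet, $|X_{-1}'|\le|X_0'|/\rho(X_0)$. If $j\notin J$,
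then $j-1\in J$ and $X_j'=p'(X_{j-1})X_{j-1}'-bX_{j-2}'$. So by
induction all $X_j'$ are moderate. Thus $|Z_j'|^{\pm1}$ is moderate for
$0\le j\le m$, and Lemma~\ref{dist}(c) shows that the growth is
moderate.

Let $\xi\in D_w$. By Lemma~\ref{dist}(b), orbits which start on the
sheet through $Z_0(\xi)$, within distance $K^{-C}$ of this point, stay
bounded for $m$ steps. The inverse function theorem now extends the
$X_j$ to a disk of radius $K^{-C}$ about $\xi$, with moderate bounds of
the same kind. This gives the extension beyond $\overline{D_w}$.

Let $j<j'$ be consecutive in $J$, so that $j'-j\le2$. By
Lemma~\ref{sheet}, on a disk of radius $K^{-C}$ about $\xi$ the point
$Z_j$ is within tiny distance of one sheet $P_{l-1}\circ P_l^{-1}$. So
$X_{j'}-F(X_j)$ is tiny there, where $F=P_{l+j'-j}\circ P_l^{-1}$. The
inverse branches of both polynomials are univalent on all disks which
avoid $V$. Kraus' inequality, the chain rule and Cauchy's estimates give
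\[
 |\cS X_{j'}-\cS X_j|\le\frac{6|X_j'|^2}{\rho(X_j)^2}
 +\frac{6|X_{j'}'|^2}{\rho(X_{j'})^2}+\text{tiny}
\]
at $\xi$. Since $\cS X_m=0$, summation yields $|\cS X_j|\le13\omega^2$.
By \eqref{adm} and Nehari's theorem, $X_j$ is univalent, and
Bieberbach's inequality gives $\nu\le4/\beta$.
\end{proof}

The next lemma uses that $\gamma$ is a covering, so that no holomorphic
disk in $S$ can be much larger than the image of $B(w,1)$ suggests.

\begin{lemma}\label{stop}
We have $r<100s$.
\end{lemma}

\begin{proof}
Suppose that $r=100s$. On $D(\xi_0,50s)$, Koebe's theorem gives
$|X_j'|\ge cK^{-1/20}$ for $j\in J$, and Cauchy's estimate gives
$|X_j'|\le CK^{1/20}$ for all $j$. By Lemma~\ref{dist}(c), the growth of
the orbit is $\lesssim K^{1/5}$. So the cyclic sequence
$Z=(Z_j)_{0\le j<m}$ satisfies $G(Z)\le K^{1/2}$ and $\delta(Z)\le K$ on
this disk.

The continuum $f_m(x_0(B(w,1)))$ contains $\xi_0$, lies in
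$D(\xi_0,2s)$, and has diameter at least $s/2$. The identity
$X_j\circ f_m\circ x_0=f_j\circ x_0$ holds near $w$, hence on $B(w,1)$.
By \eqref{shadow}, $\delta(Z)$ is therefore tiny on the continuum. By
Beurling's estimate it is tiny on $D(\xi_0,25s)$.

Thus $\pi\circ Z$ is defined on $D(\xi_0,25s)$. By Lemma~\ref{inner}(b),
it has the form $\gamma\circ\psi$, where $\psi(\xi_0)$ is at tiny
hyperbolic distance from $w$. For $|\xi-\xi_0|=5s$ the Schwarz lemma
gives $\psi(\xi)\in B(w,1)$. But up to tiny errors,
$x_0(\psi(\xi))=X_0(\xi)=X_m(\xi)=\xi$ and $x_0(w)=\xi_0$. So
$s_0(w)\ge4s$, a contradiction.
\end{proof}

\begin{lemma}\label{energy}
We have $\int_{D_w}\omega^2\ge c$, where the integral is with respect to
area.
\end{lemma}

\begin{proof}
By Lemmas~\ref{cont} and \ref{stop} and the maximality of $r$, there is
a point $\xi_*\in\overline{D_w}$ where
\[
 \omega\beta=1/100\qquad\text{or}\qquad\omega=K^{10}
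 \qquad\text{or}\qquad\nu=K^{10}.
\]
Note that $|\nabla\log\omega|\le\nu+\omega$. In the first case, $\omega$
is therefore comparable to $1/\beta(\xi_*)$ on
$D(\xi_*,\beta(\xi_*)/2)$. In the second case, $\omega\ge e^{-2}K^{10}$
on $D_w\cap D(\xi_*,K^{-10})$, and then $r\ge K^{-10}$ by \eqref{init}.
In both cases the lemma follows.

We show that the third case does not occur. Suppose that
$\Theta=X_j''/X_j'$ has modulus $K^{10}$ at $\xi_*$ for some $j\in J$.
Since $\Theta'=\cS X_j+\Theta^2/2$, we have $|\Theta'|\le14K^{20}$. So
$|\Theta|\ge K^{10}/2$ along the first $K^{-10}/28$ of the radius from
$\xi_*$ towards $\xi_0$. By \eqref{init} this segment does not reach
$\xi_0$. At its inner end, $\beta$ has a value $\beta_1\le5K^{-10}$, and
$\beta_1|\Theta|\ge1/56$.

Regard $u=(X_j')^{-1/2}$ on this radius as a function of
$\beta\in[\beta_1,r]$. Then $|u'/u|=|\Theta|/2$ and
$|u''/u|=|\cS X_j|/2\le7\cdot10^{-4}\beta^{-2}$. The functions
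$Y=\beta u'$ and $W=u-\beta u'$ satisfy
\[
 \beta Y'=Y+\beta^2u'',\qquad\beta W'=-\beta^2u'' .
\]
At $\beta_1$ we have $|u|\le112|Y|$, and hence $|W|\le113|Y|$. As long
as the last inequality holds, $|\beta^2u''|\le|Y|/10$. So this
inequality persists, and
\[
 |Y(r)|\ge(r/\beta_1)^{9/10}\,|u(\beta_1)|/112 .
\]
On the other hand $|Y(r)|\le rK^{1+1/40}$ by \eqref{init}. It follows
that $|u(\beta_1)|\le K^{-7}$. Hence $|X_j'|\ge K^{14}$ at this point,
which contradicts $\omega\le K^{10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $X_j^w$ for the functions belonging to $w\in\cW$. By
Lemma~\ref{energy} and univalence,
\begin{equation}\label{sum}
 T\lesssim\sum_{j=0}^m\ \sum_{w:\,j\in J(w)}\ \int_{X_j^w(D_w)}\rho^{-2}.
\end{equation}
Fix $j$ and a point $x$, and consider those $w$ in the inner sum for
which $x=X_j^w(\xi_w)$ with $\xi_w\in D_w$. If there are any, then
$|x|\le2$ and $\rho(x)\ge K^{-13}$. Each point $Z_j^w(\xi_w)$ is within
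tiny distance of one of the at most $A$ points of $\cC$ over $x$. Group
the $w$ according to this point.

The orbits have moderate growth. So by Lemma~\ref{dist}(b), within one
group all the end values $\xi_w=X_m^w(\xi_w)$ are at tiny distance from
a common point $\xi^*$. In particular $|x_0(w)-\xi^*|\le101s_0(w)$.
Apply Lemma~\ref{count}(b) to each of the $\lesssim\log q$ dyadic ranges
of $s_0(w)$. We find that a group has $\lesssim A\log q$ members. Thus
for fixed $j$, the domains of integration in \eqref{sum} cover no point
more than $\lesssim A^2\log q$ times.

The integral of $\rho^{-2}$ over $\{|x|\le2,\ \rho\ge K^{-13}\}$ is
$\lesssim A\log q$. So \eqref{sum} gives $T\lesssim qA^3\log^2q$. For
large $q$ this contradicts $T=qA^3\log^3q$. Hence \eqref{ass} fails for
all large $n$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
First let $|c|$ be large in terms of $d$. Along a periodic orbit,
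$R=\max|x_j|$ satisfies $R^d\le|c|+2R$. So
$|x_j|^d\ge|c|-2R\ge|c|/2$, and hence $|p'(x_j)|\ge4$ for all $j$.
Tangent vectors $(v_1,v_2)$ with $|v_1|\ge|v_2|$ keep this property, and
$|v_1|$ grows by a factor of at least $3$ in each step. As $|b|<1$,
every periodic point is a saddle, and there is nothing to prove.

The remaining values of $c$ form a bounded set. One dilation normalizes
all of these maps, with $L$ bounded in terms of $d$, and
Theorem~\ref{main} applies.
\end{proof}

\end{document}
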